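\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathrm D}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{\bar v}
\newcommand{\bu}{\bar u}
\newcommand{\bp}{\bar p}
\newcommand{\bs}{\bar s}
\newcommand{\bU}{\overline U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}

\title[Global stability for the inflow problem]{Global Convergence to Boundary Layer, Rarefaction and Shock of Arbitrary Strength for the Inflow Problem of the 1D Navier--Stokes Equations}
\author{Claude}
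\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Matsumura predicted the long-time behavior of the inflow problem for the one-dimensional barotropic Navier--Stokes equations. For subsonic boundary values his list has thirteen patterns, and the richest consists of a degenerate boundary layer, a 1-rarefaction and a viscous 2-shock. We prove that this pattern attracts every solution with $H^1$ initial data bounded away from vacuum, up to a shift of the shock. No smallness is required of the three waves or of the initial perturbation, and the shock need not start far from the boundary. The same holds for every pattern of the list whose boundary layer is not compressive. The remaining patterns are globally stable when the compressive layer is weak, with a threshold that depends only on the boundary value and the adiabatic exponent. We also cover the supersonic patterns that contain neither a 1-shock nor a boundary layer. The main tool is an exact entropy identity for shocks of any strength, in which each level of the reference wave moves with its own speed.
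\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A viscous barotropic gas that enters the half-line $y>0$ through its end point is described by
\begin{equation}\label{eq:euler}
\rho_t+(\rho u)_y=0,\qquad (\rho u)_t+(\rho u^2+\rho^\gamma)_y=u_{yy},\qquad (\rho,u)(t,0)=(\rho_-,u_-),
\end{equation}
where $\gamma>1$ and $\rho_-,u_->0$. Let $v=1/\rho$, and let $x=\int_0^y\rho$ be the mass between the boundary and the point $y$. With
\[
p(v)=v^{-\gamma},\qquad m=\frac{u_-}{v_-},\qquad \D=\partial_t+m\partial_x,
\]
the problem for $U=(v,u)$ becomes (see \cite{MN01})
\begin{equation}\label{eq:NS}
\begin{aligned}
&\D v=u_x,\qquad \D u+p(v)_x=\Big(\frac{u_x}{v}\Big)_x,\qquad t>0,\ x>0,\\
&U(t,0)=U_-,\qquad U(0,x)=U_0(x),\qquad U(t,\infty)=U_+ .
\end{aligned}
\end{equation}
The particle paths are the lines $x-mt=\mathrm{const}$. Put $c(v)=\sqrt{-p'(v)}$ and define $v_*$ by $c(v_*)=m$. The boundary value is subsonic, sonic or supersonic according as $v_-<v_*$, $v_-=v_*$ or $v_->v_*$.

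We study the patterns that join $U_-$ to $U_+$ through two intermediate states $U_1,U_2$ as follows. Each of the three waves may be absent.
\begin{enumerate}
\item[(P1)] \emph{Boundary layer.} Either $U_1=U_-$, or $v_-,v_1\in(0,v_*]$ and $u_1=mv_1$. Then \eqref{eq:NS} has a monotone stationary solution $U^{BL}(x)$ going from $U_-$ to $U_1$. It is \emph{expansive} if $v_1>v_-$, \emph{compressive} if $v_1<v_-$, and degenerate if $v_1=v_*$.
\item[(P2)] \emph{1-rarefaction.} Either $U_2=U_1$, or $v_2>v_1\ge v_*$ and $u_2=u_1+\int_{v_1}^{v_2}c$. We write $U^{r_1}(x/t)$ for the centered wave. Its speeds $m-c(v)$ are nonnegative.
\item[(P3)] \emph{2-wave.} Either $v_+\le v_2$ and $u_+=u_2+\int_{v_+}^{v_2}c$, which gives a centered rarefaction $U^{r_2}(x/t)$, or
\[
v_+>v_2,\qquad u_+=u_2-\sigma(v_+-v_2),\qquad \sigma=\sqrt{\frac{p(v_2)-p(v_+)}{v_+-v_2}},
\]
which gives a viscous shock $U^S(x-(m+\sigma)t)$.
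\end{enumerate}
For subsonic $U_-$, these are the thirteen patterns in Matsumura's classification \cite{M01}.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $\gamma>1$, and let $U_-$ and $U_+$ be joined by a pattern \textup{(P1)--(P3)}. If the boundary layer is compressive, assume that $v_-<v_*$ and $v_--v_1\le\delta_0$, where $\delta_0>0$ is a constant depending only on $\gamma$ and $U_-$. Let $U_0$ be any initial datum with
\begin{equation}\label{eq:data}
U_0-U_+\in H^1(\R_+),\qquad \inf v_0>0,\qquad U_0(0)=U_- .
\end{equation}
Then \eqref{eq:NS} has a unique global solution with $U-U_+\in C([0,\infty);H^1)$ and $u_x\in L^2_{loc}([0,\infty);H^1)$, and for some constant $C$,
\begin{equation}\label{eq:uniform}
C^{-1}\le v(t,x)\le C,\qquad \|U_x(t)\|_{L^2}\le C\qquad\text{for all }t,x\ge0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:conv}
\lim_{t\to\infty}\ \sup_{x>0}\Big|U(t,x)-\Big(U^{BL}(x)+U^{r_1}\Big(\frac xt\Big)+W(t,x)-U_1-U_2\Big)\Big|=0 .
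\end{equation}
Here $W=U^{r_2}(x/t)$ if the 2-wave is a rarefaction. If it is a shock, then $W=U^S(x-(m+\sigma)t-X(t))$ for a $C^1$ shift $X$ with $\dot X(t)\to0$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Unless the boundary layer is compressive, the theorem has no smallness hypothesis of any kind. This applies in particular to the pattern with a degenerate layer, a 1-rarefaction and a 2-shock.
\item When the layer is compressive, the 2-wave and the initial datum are still arbitrary.
\item Nothing is assumed about the initial position of the shock. It may have to emerge from the boundary.
\item The theorem does not cover strong compressive layers, compressive layers with a sonic or supersonic boundary value, or the supersonic patterns containing a 1-shock. We do not claim that $X(t)$ converges.
\end{enumerate}
\end{remark}

\subsection{Related results}
After the classification in \cite{M01}, Matsumura and Nishihara \cite{MN01} proved the stability of boundary layers and of their superpositions with rarefactions. Huang, Matsumura and Shi \cite{HMS03} treated a shock that starts far from the boundary; see also \cite{HKKL}. Shi \cite{S03} considered rarefactions with supersonic boundary values. The last two subsonic patterns, in which a degenerate layer coexists with a shock, were settled by Han, Kang, Kim, Kim and Oh \cite{HKKKO}, whose paper is our starting point. They assume that the rarefaction and the shock are weak, that the shock is initially far from the boundary, and that the perturbation is small in $H^1$. An analogue for heat-conducting gases, with a large rarefaction and a weak shock, is in \cite{HKLO}. All these results are local. Special classes of large perturbations, allowing large oscillations of the density, were handled in \cite{FLWZ14,BFHZ}.

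On the whole line, rarefactions attract all data \cite{MN92}, and strong shocks are stable under small perturbations of zero mass \cite{VY}. The method of $a$-contraction with shifts of Kang and Vasseur \cite{KV21,KVInv} controls arbitrary perturbations of weak shocks for degenerate viscosities, and it was extended to isothermal flows in \cite{EEKO}. It led to the stability of weak composite waves \cite{KVW23}. For constant viscosity and $\gamma>1$, Zhang and Zhao \cite{ZZ} recently proved convergence to a shock for large data, provided that its strength is below a threshold depending on the data. Blochas and Cheng \cite{BC} showed that $a$-contraction can fail for strong viscous shocks.

\subsection{Ideas of proof}
As in \cite{KV21,VY}, we treat the shock with the effective velocity $h=u-(\ln v)_x$ of \cite{Sh,BD}. As in \cite{KV21}, we use a weighted relative entropy. The new step is to give up the rigid shift. We compare the solution with a monotone function $\bv$, going from $v_2$ to $v_+$, whose levels move relative to the gas with the speed
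\[
\sigma r,\qquad r=\frac{p(v)}{p(\bv)} .
\]
Thus $\bv$ need not be a translate of the shock profile. We measure its distortion by an entropy $K[\bv]\ge0$ of its slope. With $\bp=p(\bv)$, $\bs=(\ln\bv)_x$ and $\chi=h-u_2-(\bp-p(v_2))/\sigma$, one finds on the whole line
\begin{equation}\label{eq:key}
\frac{d}{dt}\Big(\int\frac{\chi^2/2+Q(v|\bv)}{\bp}\,dx+K[\bv]\Big)
=-\int\frac{r_x^2}{\gamma r}\,dx-\int\bs\Big(\frac{\gamma\sigma r}{2\bp}\chi^2+\sigma\bv\,\Phi(r)\Big)dx ,
\end{equation}
where $Q(v|\bv)$ is the relative internal energy and $\Phi\ge0$. This identity involves no expansion and no Poincar\'e inequality, so it holds for all shocks and all solutions.

The inflow boundary raises three further difficulties.

First, the boundary injects the entropy of $h$ at an uncontrolled rate. We therefore use the physical energy near the boundary, where the estimate of \cite{MN01,HKKKO} for expansive layers applies, and pass from $u$ to $h$ in a wedge behind the shock. The errors made there are small because the wedge is wide. To have a wide wedge from the start, we take as reference the pattern at time $t+\beta$ with $\beta$ large. This costs an initial energy $O(\beta)$, while all errors add up to $O(\beta^{1/2})$.

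Second, the levels of $\bv$ stall where the density is low, and could fall into that wedge. We push them forward with a small extra speed. The push turns out to be dissipative, because the levels concerned lie on the subsonic side of the shock.

Third, a compressive layer produces a term of the size of the pressure, which the physical energy does not control. We bound its time integral by the dissipation. For this we combine the particle formula of Kazhikhov and Shelukhin \cite{KS} with an energy estimate in a layer that shrinks when the dissipation is large.

Section \ref{sec:2} collects the properties of the waves. Section \ref{sec:3} constructs the reference wave and states the a priori estimates, which are proved in Sections \ref{sec:4} and \ref{sec:5}. Appendix \ref{app:A} proves global existence and is independent of Sections \ref{sec:4} and \ref{sec:5}. Appendix \ref{app:B} proves the convergence.

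\section{Preliminaries}\label{sec:2}

\subsection{Boundary layer solution}
The stationary solution is given by $u^{BL}=mv^{BL}$ and
\begin{equation}\label{eq:BL}
\frac{u^{BL}_x}{v^{BL}}=p(v^{BL})-p(v_1)+m^2(v^{BL}-v_1),\qquad v^{BL}(0)=v_- .
\end{equation}
As a function of $v^{BL}$, the right side is strictly convex, decreases on $(0,v_*)$ and vanishes at $v_1$. This gives the following facts; see also \cite{MN01} and \cite[Lemma 2.1]{HKKKO}.

\begin{lemma}\label{lem:BL}
One has $|U^{BL}-U_1|\le C(1+x)^{-1}$ and $|U^{BL}_x|+|U^{BL}_{xx}|\le C(1+x)^{-2}$. An expansive layer satisfies $0\le u_x^{BL}\le v^{BL}p(v^{BL})$. If $v_-<v_*$ and $0<\delta_B:=v_--v_1\le v_-/2$, then
\[
|U^{BL}-U_1|+|U^{BL}_x|\le C\delta_Be^{-\kappa x},
\]
with $C,\kappa>0$ depending only on $\gamma$ and $U_-$.
\end{lemma}
We set $\delta_B=0$ if the layer is not compressive.

\subsection{Rarefaction wave}
Let $w_l\le w_r$ be the extreme speeds of one of the rarefactions. Let $w(\tau,x)$ solve $w_\tau+ww_x=0$ with a smooth nondecreasing datum $w_0$ that equals $w_l$ for $x\le0$ and $w_r$ for $x\ge1$, and whose derivative is unimodal. Along characteristics $w_x=w_0'/(1+\tau w_0')$. Hence $0\le w_x\le1/\tau$ and $\|w_{xx}\|_{L^1}\le2/\tau$. Define $U^{R_1}(\tau,x)$ by $m-c(v^{R_1})=w$ and $U^{R_2}(\tau,x)$ by $m+c(v^{R_2})=w$, with the velocity taken on the rarefaction curve.

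\begin{lemma}\label{lem:R}
Each $U^R$ solves $\D v=u_x$, $\D u+p(v)_x=0$ and is constant on each side of $[w_l\tau,w_r\tau+1]$. For $\tau\ge1$,
\[
u^R_x\ge0,\qquad \|U^R_x\|_{L^\infty}+\|U^R_{xx}\|_{L^1}\le C/\tau .
\]
Also $U^{R_1}(\tau,0)=U_1$, and $U^R(t+\beta,x)-U^r(x/t)\to0$ uniformly as $t\to\infty$, for each fixed $\beta$.
\end{lemma}

\subsection{Viscous shock wave}
Put $p_2=p(v_2)$ and
\[
g(v)=p_2-p(v)-\sigma^2(v-v_2),\qquad vg'(v)=\gamma p(v)-\sigma^2v .
\]
The function $g$ is strictly concave and positive on $(v_2,v_+)$, with simple zeros at both ends. Fix $v_\sharp\in(v_2,v_+)$ with $g'(v_\sharp)>0$. The shock profile \cite{MN85} is determined by
\begin{equation}\label{eq:shock}
\sigma(\ln v^S)'=g(v^S),\qquad v^S(0)=v_\sharp,\qquad u^S=u_2-\sigma(v^S-v_2).
\end{equation}

\subsection{Estimates on the relative quantities}
Let $Q(v)=v^{1-\gamma}/(\gamma-1)$, and write $F(v|\bv)=F(v)-F(\bv)-F'(\bv)(v-\bv)$ for $F=p,Q$. Put $\bp=p(\bv)$, $r=p(v)/\bp$, and
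\[
\Theta(r)=\int_1^r\lambda^{-1/\gamma}d\lambda,\qquad \Phi(r)=r\Theta(r)-r+1 .
\]

\begin{lemma}\label{lem:rel}
Let $\bv$ range over a compact subset of $(0,\infty)$. For all $v>0$,
\begin{gather}
\frac{(v-\bv)^2}{v\bv}\le\frac{p(v|\bv)}{\gamma\bp},\label{eq:MN}\\
\ln^2(v/\bv)+\min\{1,(\sqrt r-1)^2\}\le CQ(v|\bv),\qquad v+v^{1-\gamma}\le C(1+Q(v|\bv)),\label{eq:Q}\\
Q(v)-Q(\bv)=\frac{\bv\bp}{\gamma}\Theta(r),\qquad \Theta(r)\ge-\frac{\gamma}{\gamma-1},\qquad \Phi(r)\ge(\sqrt r-1)^2 .\label{eq:Theta}
\end{gather}
\end{lemma}
\begin{proof}
With $\lambda=\bv/v$, \eqref{eq:MN} is the inequality $\lambda^{\gamma+1}-(\gamma+1)\lambda+\gamma\ge\gamma(\lambda-1)^2$ used in \cite[Section 4]{HKKKO}. It holds because the quotient of the left side by $(\lambda-1)^2$ is increasing and equals $\gamma$ at $\lambda=0$. For \eqref{eq:Q}, compare the two sides near $v=0,\bv,\infty$. The first two claims of \eqref{eq:Theta} follow from $\Theta=\frac\gamma{\gamma-1}(r^{1-1/\gamma}-1)$. The last follows from $\Theta\ge\ln r\ge2(1-r^{-1/2})$.
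\end{proof}

For a smooth reference $\bU=(\bv,\bu)$, put $\phi=v-\bv$, $\psi=u-\bu$, $\varpi=p(v)-\bp$, and
\[
\eta^u=\frac{\psi^2}2+Q(v|\bv),\qquad \cR_v=\D\bv-\bu_x,\qquad \cR_u=\D\bu+\bp_x-\Big(\frac{\bu_x}{\bv}\Big)_x .
\]
For any Lipschitz $\bv$ we have
\begin{equation}\label{eq:DQ}
\D Q(v|\bv)=-\varpi u_x+\phi\,\D\bp .
\end{equation}
Adding $\psi$ times the equation for $\psi$ gives the usual relative energy identity
\begin{equation}\label{eq:idu}
\D\eta^u+\Big[\psi\varpi-\psi\Big(\frac{u_x}v-\frac{\bu_x}{\bv}\Big)\Big]_x
=\mathcal P^u:=-\frac{\psi_x^2}{v}+\frac{\bu_x\phi\psi_x}{v\bv}-\bu_xp(v|\bv)-\psi\cR_u+p'(\bv)\phi\cR_v .
\end{equation}

\subsection{Identities along particle paths}
Let $s=(\ln v)_x$ and $h=u-s$. Since $\D\ln v=u_x/v$ and $p_x=-\gamma ps$,
\begin{equation}\label{eq:h}
\D h=-p_x,\qquad \D s=\D u-\gamma ps .
\end{equation}
Let $P(t)=(p-u_x/v)(t,0)$, $\Gamma(t)=\int_0^tP$ and $\Psi(t,x)=\int_0^x(u-u_-)$. Integrating the momentum equation over $(0,x)$ gives $\D\Psi=u_x/v-p+P$. Hence
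\begin{equation}\label{eq:particle}
\D(\ln v-\Psi+\Gamma)=p ,
\end{equation}
which is a form of the formula of \cite{KS}. The particle at $(t,x)$ enters the domain at time $t_e=(t-x/m)_+$, either through the boundary or as part of the initial gas.

\section{A priori estimate and proof of Theorem \ref{thm:main}}\label{sec:3}

\subsection{Existence}
Local existence and uniqueness for the data \eqref{eq:data} are standard; see \cite{MN01,FLWZ14} and \cite[Proposition 3.1]{HKKKO}. The existence time depends only on $\|U_0-U_+\|_{H^1}$ and $\inf v_0$. Appendix \ref{app:A} proves the following.

\begin{proposition}\label{prop:exist}
The solution is global. There are $C,N\ge1$ such that for all $t\ge0$,
\[
\|u(t)-u_+\|_{L^2}^2+\|v(t)\|_{L^\infty}+\|1/v(t)\|_{L^\infty}\le C(1+t)^N .
\]
\end{proposition}

\subsection{Construction of the reference wave}
Fix a smooth nonincreasing $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, such that
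\begin{equation}\label{eq:zeta}
|\zeta'|+|\zeta''|\le C_\nu\big(\zeta(1-\zeta)\big)^{1-\nu}\qquad\text{for every }\nu\in(0,1).
\end{equation}
The usual step built from $e^{-1/x}$ has this property. Two parameters, $\e$ small and then $\beta$ large, will be fixed later. Put
\[
\tau=t+\beta,\qquad z=x-m\tau .
\]
The coordinate $z$ is constant along particle paths, so $\D=\partial_t$ in the variables $(t,z)$. For $z\le0$ we define
\[
\bU=U^b+U^{R_1}(\tau,x)-U_1,\qquad U^b=U_1+\zeta\Big(\frac{4x}{m\tau}\Big)\big(U^{BL}(x)-U_1\big).
\]
For large $\beta$ this equals $U_2$ near $z=0$.

If the 2-wave is a rarefaction, we put $\bU=U^{R_2}(\tau,x)$ for $z\ge0$, and $\Omega=\R_+$. If it is a shock, we put $\Omega=\{x:z\le0\}$ and define $\bU$ on $z\ge0$ below.

\begin{lemma}\label{lem:ref}
Let $\beta$ be large. Then $\bU(t,0)=U_-$, the function $\bv$ stays in a fixed compact subset of $(0,\infty)$, and on $\Omega$
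\[
|\bU_x|\le\frac C{(1+x)^2}+\frac C\tau,\qquad |\cR_v|\le\frac C{\tau^2}1_{\{z\le0\}},\qquad \|\cR_u\|_{L^1(\Omega)}\le\frac{C\ln\tau}\tau .
\]
Moreover $0\le\bu_x\le2\bv\bp$ on $\Omega$, with one exception. If the layer is compressive, then on $z\le0$ we have instead $v_1\le\bv\le v_-$ and $|\bu_x|\le C\delta_Be^{-\kappa x}$, with $C$ depending only on $\gamma$ and $U_-$.
\end{lemma}
\begin{proof}
The cutoff produces residuals of size $O(\tau^{-2})$ on $m\tau/4\le x\le m\tau/2$, and these are the only contribution to $\cR_v$. The viscous term of a rarefaction is $O(1/\tau)$ in $L^1$. Since $|v^{R_1}-v_1|\le Cx/\tau$, the remaining interaction terms are bounded by a multiple of
\[
(|U^b_x|+|U^b_{xx}|)\,|v^{R_1}-v_1|+|v^{R_1}_x|\,(|v^b-v_1|+|U^b_x|)\le\frac{C}{\tau(1+x)}1_{\{z\le0\}} .
\]
This proves the bounds on the residuals. For an expansive layer, $u^b_x\ge0$. For $x\le\sqrt\tau$ we have $\bv=v^{BL}+O(\tau^{-1/2})$ and $\bu_x\le v^{BL}p(v^{BL})+C/\tau$. For $x\ge\sqrt\tau$ we have $\bu_x\le C/\tau$. Hence $\bu_x\le2\bv\bp$. A compressive layer is not followed by a 1-rarefaction, so the last claim follows from Lemma \ref{lem:BL}.
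\end{proof}

\subsection{Construction of the moving levels}\label{sec:levels}
Suppose that the 2-wave is a shock. For each $\theta\in I=[\ln v_2,\ln v_+]$ we move the level $\ln\bv=\theta$ along a curve $z=Z(t,\theta)$, given by
\begin{equation}\label{eq:Z}
Z_t=\sigma e^{\gamma\theta}p(v(t,Z))+b(t,Z),\qquad Z(0,\theta)=\beta+\frac{\theta-\ln v_2}{|I|},\qquad b(t,z)=\e\,\zeta\Big(\frac z{\e\tau}\Big).
\end{equation}
Here $v$ is regarded as a function of $(t,z)$.

\begin{lemma}\label{lem:Z}
Problem \eqref{eq:Z} has a global solution such that, on bounded time intervals, $Z$ is Lipschitz and $J=Z_\theta$ lies between two positive constants. It satisfies $Z\ge\max\{\beta,\e\tau\}$.
\end{lemma}
\begin{proof}
Fix $T$. The region $z\ge0$ consists of initial gas. By \eqref{eq:h}, $\D s\in L^2((0,T)\times\R_+)$. So $\omega(z)=\sup_{t\le T}|p_z(t,z)|$ belongs to $L^2(\R_+)$. Mollify $p$ in $z$, which gives $p^n$ with $|p^n_z|\le\omega^n$, and let $Z^n$ be the corresponding flow. Its speed lies between two positive constants, so
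\[
\int_0^T|p_z^n(t,Z^n)|\,dt\le C\int_\beta^{C_T}\omega^n\,dz\le C .
\]
The derivative $J^n$ solves $J^n_t=(\sigma e^{\gamma\theta}p^n_z+b_z)J^n+\gamma\sigma e^{\gamma\theta}p^n$, whose source is positive and bounded. Hence $C^{-1}\le J^n\le C$ uniformly in $n$. The Arzel\`a--Ascoli theorem and a diagonal argument give $Z$. Finally $Z_t>0$, and $Z_t>\e$ wherever $Z\le\e\tau$.
\end{proof}

For $z\ge0$ define $\bv$ by $\ln\bv(t,Z(t,\theta))=\theta$, with $\bv=v_2$ to the left of all the levels and $\bv=v_+$ to their right. Put
\[
\bu=u_2+\frac{\bp-p_2}\sigma,\qquad \bs=(\ln\bv)_x\ge0,\qquad S=\sigma r+b .
\]
Then $\bU$ is locally Lipschitz and joins $U_2$ to $U_+$. It equals $U_2$ on $0\le z\le\e\tau$, and $\D\bv+S\bv_x=0$ on $z\ge0$. In integrals involving $\bs$ or $g(\bv)$, it is understood that $z\ge0$. We measure the distortion of $\bv$ by
\begin{equation}\label{eq:K}
K(t)=\frac1\sigma\int_I\big(j-1-\ln j\big)\,d\theta\ge0,\qquad j=\frac{g(e^\theta)\,J}{\sigma}.
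\end{equation}
It is finite because $\ln g$ is integrable. By \eqref{eq:shock}, it vanishes exactly when $\bv$ is a translate of $v^S$.

\subsection{A priori estimate}
In the shock case let
\[
\alpha=1-\zeta\Big(\frac{4z}{\e\tau}\Big),\qquad \chi=h-\bu=\psi-s,\qquad \eta^h=\frac{\chi^2}2+Q(v|\bv).
\]
The weight $\alpha$ rises from $0$ to $1$ on $\e\tau/4\le z\le\e\tau/2$, where $\bU=U_2$. Define
\begin{gather*}
E(t)=\int_0^\infty\Big((1-\alpha)\eta^u+\alpha\frac{p_2}{\bp}\eta^h\Big)dx+p_2K,\qquad
\cD_u=\int_0^\infty(1-\alpha)\frac{\psi_x^2}v\,dx,\\
\cD_h=p_2\int_0^\infty\alpha\frac{r_x^2}{\gamma r}\,dx,\qquad
\cG=p_2\int\bs\Big(\frac{\gamma\sigma r}{2\bp}\chi^2+\sigma\bv\,\Phi(r)\Big)dx .
\end{gather*}
In the rarefaction case we take $\alpha=K=\cG=0$. In both cases $E\ge\int Q(v|\bv)\,dx$. For a compressive layer put
\[
\cO(t)=\int_0^{m\tau}e^{-\kappa x}p(v|\bv)\,dx ,
\]
and otherwise put $\cO=0$.

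\begin{proposition}\label{prop:L2}
Under the assumptions of Theorem \ref{thm:main}, the parameters $\e$ and $\beta$ can be chosen so that
\[
\sup_{t\ge0}E(t)+\int_0^\infty(\cD_u+\cD_h+\cG+\cO)\,dt<\infty .
\]
In the shock case, the position $\Sigma(t)=Z(t,\ln v_\sharp)$ satisfies $\Sigma\ge2\e\tau$ and $\Sigma-2\e\tau\to\infty$.
\end{proposition}

\begin{proposition}\label{prop:H1}
With this choice, \eqref{eq:uniform} holds, and
\[
\sup_{t\ge0}\Big(\|U(t)-\bU(t)\|_{L^2}^2+\int_t^{t+1}\|U_t\|_{L^2}^2\,dt'\Big)<\infty .
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
Proposition \ref{prop:exist} gives the global solution, and Proposition \ref{prop:H1} gives \eqref{eq:uniform}. Appendix \ref{app:B} deduces \eqref{eq:conv} and $\dot X\to0$ from Propositions \ref{prop:L2} and \ref{prop:H1}. The shift is $X(t)=\Sigma(t)+m\beta-\sigma t$. \qed

\section{$L^2$-perturbation estimate}\label{sec:4}
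At $t=0$ the reference is bounded and equals $U_+$ for $x\ge C\beta$. Hence $E(0)\le\Lambda_0\beta$, where $\Lambda_0$ depends on the data but not on $\e$ or $\beta\ge1$. Put $\Lambda=6\Lambda_0$. In this section we assume that
\begin{equation}\label{eq:boot}
E(t)+\int_0^t(\cD_u+\cD_h+\cG)\,dt'\le\Lambda\beta\qquad\text{for }0\le t\le T ,
\end{equation}
and we improve the constant. The parameter $\e$ will depend on $\Lambda$, and $\beta$ is taken large last. Unless stated otherwise, constants may depend on the pattern, the data and $\e$, but not on $\beta$ or $T$. We write $e(t)$ for any nonnegative function with
\[
\int_0^\infty e(t)\,dt\le C\beta^{1/2}.
\]

\subsection{Estimate on the layer and the rarefactions}

\begin{lemma}\label{lem:exp}
There is $C_B$, depending only on $\gamma$ and $U_-$, such that
\[
\int_\Omega\mathcal P^u\,dx\le-\frac7{16}\int_\Omega\frac{\psi_x^2}v\,dx+C_B\delta_B\cO+e(t).
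\]
\end{lemma}
\begin{proof}
By Young's inequality and \eqref{eq:MN},
\begin{equation}\label{eq:young}
\frac{\bu_x\phi\psi_x}{v\bv}\le\frac{\psi_x^2}{2v}+\frac{\bu_x^2}{2\gamma\bv\bp}\,p(v|\bv).
\end{equation}
Where $0\le\bu_x\le2\bv\bp$, the last term is at most $\bu_xp(v|\bv)$, so it is absorbed. In a compressive layer, this term and $-\bu_xp(v|\bv)$ contribute at most $C_B\delta_B\cO$.

Let $D=\int_\Omega\psi_x^2/v$ and $M=\|\psi\|_{L^\infty(\Omega)}$. Since $\psi(t,0)=0$ and $v\le C+CQ(v|\bv)$,
\[
M^2\le2D^{1/2}\Big(\int_\Omega v\psi^2\Big)^{1/2}\le C(DE)^{1/2}(1+M).
\]
So $M\le C(\beta D)^{1/4}+C(\beta D)^{1/2}$, and Lemma \ref{lem:ref} gives
\[
\int_\Omega|\psi\cR_u|\le\frac D{16}+C\beta^{1/3}\Big(\frac{\ln\tau}\tau\Big)^{4/3}+C\beta\Big(\frac{\ln\tau}\tau\Big)^2=\frac D{16}+e(t).
\]
Finally $|\phi|\le C(Q(v|\bv)^{1/2}+Q(v|\bv))$, so $\int|\phi\cR_v|\le C\tau^{-2}(\sqrt{\tau\beta}+\beta)=e(t)$.
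\end{proof}

\subsection{Relative entropy identity for the shock}

\begin{lemma}\label{lem:key}
In the shock case we have $\D(\eta^h/\bp)+((r-1)\psi)_x=\mathcal P^h$ on $z>0$, where
\begin{equation}\label{eq:idh}
\mathcal P^h=-\frac{r_x^2}{\gamma r}+r_x\bs+\bs\Big[\gamma\Big(r-\frac S\sigma\Big)\chi-\frac{\gamma S}{2\bp}\chi^2+\frac{\gamma\bp}\sigma(r-1)-S\bv\,\Theta(r)\Big].
\end{equation}
Moreover,
\begin{equation}\label{eq:idK}
p_2\Big(\int\alpha\mathcal P^h\,dx+\dot K\Big)=-\cD_h-\cG+p_2\mathcal S ,
\end{equation}
where
\[
\mathcal S=\int\bs\,b\Big[-\frac\gamma\sigma\chi-\frac{\gamma\chi^2}{2\bp}-\bv\,\Theta(r)-\frac{\bv g'(\bv)}{\sigma^2}\Big]dx-\frac1\sigma\int\bs\,b_x\,dx .
\]
\end{lemma}
For $b=0$ this is the identity \eqref{eq:key}.

\begin{proof}
By \eqref{eq:h}, $\D\chi=-p_x-\D\bp/\sigma$. Combine this with \eqref{eq:DQ}, using $u_x=\psi_x+\bp_x/\sigma$ and $\psi=\chi+s$. This gives
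\[
\D\eta^h+(\varpi\psi)_x=\varpi_xs-\bp_x\Big(\chi+\frac\varpi\sigma\Big)+\D\bp\,\Big(\phi-\frac\chi\sigma\Big).
\]
Divide by $\bp$, and use $\varpi/\bp=r-1$, $\bp_x=-\gamma\bp\bs$ and $\D\bp=\gamma S\bp\bs$. We get
\[
\D\Big(\frac{\eta^h}{\bp}\Big)+((r-1)\psi)_x=r_xs+\gamma\bs(r-1)\chi+\gamma\bs\Big(\chi+\frac\varpi\sigma\Big)+\gamma S\bs\Big(\phi-\frac\chi\sigma-\frac{\eta^h}{\bp}\Big).
\]
Now $s=\bs-r_x/(\gamma r)$, and \eqref{eq:Theta} gives $\phi-Q(v|\bv)/\bp=-\bv\Theta(r)/\gamma$. This proves \eqref{eq:idh}.

The function $\theta\mapsto S(t,Z(t,\theta))$ belongs to $H^1(I)$, locally uniformly in $t$. So \eqref{eq:Z} gives $J_t=S_xJ$ almost everywhere. Since $J\,d\theta=dx$ and $J=1/\bs$,
\[
\dot K=\frac1\sigma\int\Big(\frac{g(\bv)}\sigma-\bs\Big)S_x\,dx .
\]
The function $g(\bv)$ has compact support, and its derivative is $(\gamma\bp-\sigma^2\bv)\bs$. Writing $S_x=(S-\sigma)_x$ and integrating by parts,
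\[
\dot K=-\frac1\sigma\int\bs S_x\,dx-\int\bs\Big(\frac{\gamma\bp}\sigma-\sigma\bv\Big)\Big(\frac S\sigma-1\Big)dx .
\]
Insert $S=\sigma r+b$ here and in \eqref{eq:idh}, and recall that $\alpha=1$ on the support of $\bs$. The terms $\pm\bs r_x$ cancel, and so do the terms $\pm\gamma\bp\bs(r-1)/\sigma$. Apart from the terms containing $b$, what remains is
\[
-\alpha\frac{r_x^2}{\gamma r}-\bs\Big[\frac{\gamma\sigma r}{2\bp}\chi^2+\sigma\bv\big(r\Theta(r)-r+1\big)\Big].
\]
The terms containing $b$ add up to $\mathcal S$.
\end{proof}

\begin{lemma}\label{lem:push}
If $\e$ is small enough, depending on $\Lambda$ and the shock, then
\begin{equation}\label{eq:Sigma}
\Sigma(t)\ge\beta+\Big(\frac{\sigma t}2-C\Lambda\beta\Big)_+\ge2\e\tau,\qquad p_2\mathcal S\le\frac12\cG+e(t).
\end{equation}
\end{lemma}
\begin{proof}
In this proof the constants do not depend on $\e$. We have $\cG\ge c\int_I\Phi(r)\,d\theta$ and $r\ge\frac12-C\Phi(r)$. Average $Z_t\ge\sigma r$ over $\theta\in[\ln v_2,\ln v_\sharp]$ and use that $Z$ increases with $\theta$. This gives $\Sigma\ge\beta+\sigma t/2-C\int_0^t\cG$. Together with $\Sigma\ge\beta$ and \eqref{eq:boot}, this is the first inequality. The second holds for small $\e$, and we also require $\e<\sigma/8$.

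Consequently $\bv\le v_\sharp$ on the support of $b$. There $\bv g'(\bv)/\sigma^2\ge c_1>0$. Let $B$ be the sum of the other three terms in the bracket of $\mathcal S$. By \eqref{eq:Theta}, $B\le C$. So where $r\le1/2$,
\[
bB\le C\e\le\tfrac12\sigma\bv\,\Phi(r)
\]
for small $\e$. Where $r\ge1/2$, we have $B\le C|\chi|+C(1-r)_+$, and therefore
\[
bB\le\frac12\Big(\frac{\gamma\sigma r}{2\bp}\chi^2+\sigma\bv\,\Phi(r)\Big)+Cb^2 .
\]
For small $\e$, $Cb^2\le c_1b/2$. Finally, \eqref{eq:zeta} gives
\[
\frac{|b_x|}\sigma\le\frac C\tau\sqrt{b/\e}\le\frac{c_1}2b+\frac C{\e\tau^2}.
\]
Since $\int\bs\,dx=|I|$, we obtain $p_2\mathcal S\le\frac12\cG+C\e^{-1}\tau^{-2}$.
\end{proof}

\subsection{Passing from $u$ to $h$}
We first record a pointwise bound. Let $q=\sqrt r$ and $0<\lambda\le1$. By \eqref{eq:Q}, the set $\{|q-1|>\lambda\}$ has measure at most $CE/\lambda^2$. Since $\alpha$ is nondecreasing in $x$ and $q\to1$ at infinity,
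\[
\sqrt{\alpha}\,(|q-1|-\lambda)_+\le\int_x^\infty\sqrt\alpha\,|q_x|\,1_{\{|q-1|>\lambda\}}\le\frac C\lambda\sqrt{E\cD_h}.
\]
Choosing $\lambda=\min\{1,(E\cD_h)^{1/4}\}$ gives
\begin{equation}\label{eq:sup}
\sqrt\alpha\,|\sqrt r-1|\le C(E\cD_h)^{1/4}+C(E\cD_h)^{1/2},\qquad \alpha p\le C(1+E\cD_h).
\end{equation}

Now multiply \eqref{eq:idu} by $1-\alpha$ and the first identity of Lemma \ref{lem:key} by $p_2\alpha$, and integrate. There is no boundary term, because $U=\bU$ at $x=0$. Where $\alpha$ varies we have $\bU=U_2$, so the two fluxes differ by $\psi\psi_x/v$, and $\eta^h-\eta^u=s^2/2-\psi s$. Thus
\begin{equation}\label{eq:dE}
\dot E=\int(1-\alpha)\mathcal P^u\,dx-\cD_h-\cG+p_2\mathcal S+\mathcal J,\qquad
\mathcal J=\int\Big[\D\alpha\Big(\frac{s^2}2-\psi s\Big)+\alpha_x\frac{\psi\psi_x}v\Big]dx .
\end{equation}

\begin{lemma}\label{lem:glue}
$\mathcal J\le\frac1{16}\cD_u+\frac12\cD_h+e(t)$.
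\end{lemma}
\begin{proof}
All integrals are over $\e\tau/4\le z\le\e\tau/2$. There $s=\ell_x$ with $\ell=\ln(v/v_2)$. Since $\D\alpha\le0$, an integration by parts gives
\[
\mathcal J\le\int(\D\alpha)_x\psi\ell+\int\D\alpha\,\ell\psi_x+\int\alpha_x\frac{\psi\psi_x}v=:\mathcal J_1+\mathcal J_2+\mathcal J_3 .
\]
Let $\gamma'=\gamma/(\gamma-1)$ and $\nu=1/(4N\gamma')$. By \eqref{eq:zeta},
\[
|\D\alpha|+|\alpha_x|+\tau|(\D\alpha)_x|\le C\tau^{-1}\big(\alpha(1-\alpha)\big)^{1-\nu}.
\]
Proposition \ref{prop:exist} gives $|\ell|\le C\ln\tau$ and $\int\psi^2\le C\tau^N$. Hence, by \eqref{eq:Q} and H\"older's inequality,
\[
\int\ell^2\le C\beta,\qquad \int v\ell^2\le C\beta\ln^2\tau,\qquad
Y:=\int(1-\alpha)^{1-2\nu}\psi^2\le C\beta\tau^{2N\nu}.
\]
It follows that
\[
\mathcal J_1\le C\tau^{-2}(\beta Y)^{1/2}=e(t),\qquad
\mathcal J_2\le\frac{\cD_u}{32}+C\beta\,\frac{\ln^2\tau}{\tau^2}=\frac{\cD_u}{32}+e(t).
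\]
By \eqref{eq:sup}, $\alpha/v\le(\alpha p)^{1/\gamma}\le C+C(\beta\cD_h)^{1/\gamma}$. Therefore
\[
\mathcal J_3\le\frac{\cD_u}{32}+\frac{CY}{\tau^2}\sup\frac\alpha v
\le\frac{\cD_u}{32}+\frac{\cD_h}2+C\beta\tau^{2N\nu-2}+C\big(\beta^{1+1/\gamma}\tau^{2N\nu-2}\big)^{\gamma'} .
\]
The time integrals of the last two terms are $C\beta^{2N\nu}$ and $C\beta^{2N\nu\gamma'}$. Both are at most $C\beta^{1/2}$.
\end{proof}

\subsection{Estimate on the compressive layer}
In this subsection $C$ and $c$ depend only on $\gamma$ and $U_-$, while $C_0$ may also depend on $U_0$.

\begin{lemma}\label{lem:obs}
If the layer is compressive and $\delta_B$ is small, depending only on $\gamma$ and $U_-$, then
\[
\int_0^T\cO\,dt\le C\int_0^T\cD_u\,dt+CE(T)+C_0 .
\]
\end{lemma}
\begin{proof}
We work in $\mathcal Z=\{0\le t\le T,\ 0\le x\le m\tau\}$, where $\alpha=0$. Its right edge is a particle path. Put
\[
\cA(t)=\cD_u+\delta_B^2\cO+\|\cR_v\|_{L^2(0,m\tau)}^2 .
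\]
The last term is $O(\tau^{-3})$. So it suffices to prove the lemma with $\cA$ in place of $\cD_u$, and then to absorb $C\delta_B^2\int\cO$.

\medskip\noindent\emph{Step 1: moderate densities.} The function $\varrho=\sqrt v-\sqrt{\bv}$ satisfies
\[
2\D\varrho=\frac{\psi_x}{\sqrt v}+\bu_x\Big(\frac1{\sqrt v}-\frac1{\sqrt{\bv}}\Big)-\frac{\cR_v}{\sqrt{\bv}} .
\]
By \eqref{eq:MN}, $\int_0^{m\tau}|\D\varrho|^2dx\le C\cA$. Let $\varrho_*(t,x)$ be the maximum of $|\varrho|$ along the particle path over $[t_e,t]$. At time $t_e$, $\varrho$ vanishes for an injected particle and is at most $C_0$ in modulus for the initial gas. Since $t-t_e\le x/m$,
\[
\varrho_*^2\le C_0\,1_{\{x\ge mt\}}+Cx\int_{t_e}^t|\D\varrho|^2dt' .
\]
Fubini's theorem gives
\begin{equation}\label{eq:step1}
\iint_{\mathcal Z}(1+x)e^{-\kappa x}\varrho_*^2\,dx\,dt\le C\int_0^T\cA\,dt+C_0 .
\end{equation}
Let $\mathcal B=\{\varrho_*\ge\sqrt{v_1}/2\}\subset\mathcal Z$. If $v\ge v_1/4$, then $p(v|\bv)\le C\varrho^2$. If $v<v_1/4$, then the point lies in $\mathcal B$ and $p(v|\bv)\le p$. It therefore remains to bound $\iint_{\mathcal B}e^{-\kappa x}p$.

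\medskip\noindent\emph{Step 2: the stress at the boundary.} We claim that for $0\le t_0\le t\le T$,
\begin{equation}\label{eq:Gamma}
\Gamma(t)-\Gamma(t_0)\le C(1+t-t_0)+C_0e^{-ct_0}+C\int_0^te^{-c(t_0-t')_+}\cA(t')\,dt' .
\end{equation}
Use the Eulerian coordinate $y=\int_0^xv$. Put $w=u-u_-$, $\pi=p-p(v_-)$ and $\cH=\rho\,(w^2/2+Q(v|v_-))$. Then
\begin{equation}\label{eq:eul}
\cH_t+(u\cH+w\pi-ww_y)_y=-w_y^2,\qquad (\rho w)_t+(u\rho w+\pi-w_y)_y=0,
\end{equation}
and $|\pi|+\rho|w|\le C_1(1+\cH)$. Let
\[
d(t)=1+\int_0^{m\tau}\frac{u_x^2}v\,dx\le C(1+\cA),
\]
where we used $1/v\le C(1+p(v|\bv))$. With $k=(C_1+1)^2/u_-$, define a length $l(t)$ by
\[
\dot l=\frac{u_-}4-2kld,\qquad l(0)=l_0:=\frac{u_-}{8k}.
\]
Since $d\ge1$, we have $0<l\le l_0$. H\"older's inequality gives $m\tau\le y(t,m\tau)^{1-1/\gamma}(\int_0^{m\tau}v^{1-\gamma})^{1/\gamma}$. By \eqref{eq:boot}, it follows that $y(t,m\tau)\ge l_0$ for large $\beta$. Thus $\int_0^lw_y^2\,dy\le d$. With $\xi=y/l\in[0,1]$ we get $w^2\le\xi ld$, and hence $(C_1+1)|w|\le u_-/4+k\xi ld$. Consequently
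\[
(u-\xi\dot l)\cH+w\pi\ge\Big(\frac{u_-}2+k\xi ld\Big)\cH-C_1|w|,\qquad |u-\xi\dot l|\le C(1+\xi ld).
\]
Let $\omega(\xi)=(1-\xi)_+^2$, and
\[
\mathcal E=\int\omega\cH\,dy,\qquad \mathcal M=\int\omega\rho w\,dy,\qquad \mathcal F=\int|\omega'|\Big(\frac1l+\xi d\Big)\cH\,dy .
\]
Testing \eqref{eq:eul} with $\omega(y/l)$, and using $P=p(v_-)-w_y(t,0)$, gives
\[
\dot{\mathcal E}\le\frac1l\int\omega'\big[(u-\xi\dot l)\cH+w\pi-ww_y\big]dy\le-c\mathcal F+Cd
\]
and
\[
P=p(v_-)+\dot{\mathcal M}-\frac1l\int\omega'\big[(u-\xi\dot l)\rho w+\pi-w_y\big]dy\le\dot{\mathcal M}+C\Big(\mathcal F+\frac1l+d\Big).
\]
The quantity $\Xi=\mathcal E+\ln(l_0/l)\ge0$ therefore satisfies
\[
\dot\Xi+c\Big(\mathcal F+\frac1l\Big)\le Cd,\qquad \mathcal F+\frac1l\ge c\,\Xi,\qquad |\mathcal M|\le C(1+\Xi).
\]
So $P\le\frac d{dt}(\mathcal M-C_2\Xi)+Cd$ for a large constant $C_2$. This yields
\[
\Gamma(t)-\Gamma(t_0)\le C(1+\Xi(t_0))+C\int_{t_0}^td\,dt',\qquad
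\Xi(t_0)\le C_0e^{-ct_0}+C\int_0^{t_0}e^{-c(t_0-t')}d(t')\,dt' ,
\]
and \eqref{eq:Gamma} follows.

\medskip\noindent\emph{Step 3: high densities.} Let $G(t,x)=\int_{t_e}^tp\,dt'\ge0$, the integral being taken along the particle path. A particle that enters $\mathcal B$ stays there until time $T$. Integrating by parts along each path gives
\begin{equation}\label{eq:step3}
\iint_{\mathcal B}e^{-\kappa x}p\le\kappa m\iint_{\mathcal B}e^{-\kappa x}G+\int_0^{m(T+\beta)}e^{-\kappa x}G(T,x)\,dx .
\end{equation}
By \eqref{eq:particle}, $G$ is the increment of $\ln v-\Psi+\Gamma$ over $[t_e,t]$. We have $\ln v\le C+2\varrho^2$ and $|\Psi|\le Cx+\int_0^x|\psi|$, and
\[
\int_0^x|\psi|\le x\sqrt{y\,\cD_u}\le x^2\cD_u+y\le x^2\cD_u+Cx+2\int_0^x\varrho^2 .
\]
At time $t_e$, $|\ln v-\Psi|$ equals $|\ln v_-|$ if $t_e>0$, and is at most $C_0(1+x)$ if $t_e=0$. With \eqref{eq:Gamma} we get
\[
G\le C(1+x)+C\varrho^2+C\int_0^x\varrho^2+x^2\cD_u+C\int_0^te^{-c(t_e-t')_+}\cA\,dt'+C_0(1+x)e^{-ct_e}.
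\]
Multiply by $e^{-\kappa x}$ and integrate over $\mathcal B$. The first three terms are controlled by \eqref{eq:step1}, since $1_{\mathcal B}\le C\varrho_*^2$. For the last three we use Fubini's theorem and $t_e\ge t-x/m$. The total is at most $C\int_0^T\cA+C_0$.

At time $T$ we use instead $\ln v\le C+C\eta^u$ and $\int_0^x|\psi|\le x+E(T)$. So the last integral in \eqref{eq:step3} is at most $C\int_0^T\cA+CE(T)+C_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:L2}}
Outside $\Omega$ we have $(1-\alpha)\mathcal P^u=-(1-\alpha)\psi_x^2/v$. Inserting Lemmas \ref{lem:exp}, \ref{lem:push} and \ref{lem:glue} into \eqref{eq:dE} gives
\[
\dot E+\frac38\cD_u+\frac12\cD_h+\frac12\cG\le C_B\delta_B\cO+e(t).
\]
In the rarefaction case only Lemma \ref{lem:exp} is needed. Choose $\delta_0=\delta_0(\gamma,U_-)$ so small that Lemma \ref{lem:obs} applies and gives
\[
C_B\delta_B\int_0^T\cO\,dt\le\frac18\int_0^T\cD_u\,dt+\frac12E(T)+C .
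\]
Then, for large $\beta$,
\[
E(T)+\int_0^T(\cD_u+\cD_h+\cG)\,dt\le4\Lambda_0\beta+C\beta^{1/2}\le5\Lambda_0\beta<\Lambda\beta .
\]
The left side is continuous in $T$, so \eqref{eq:boot} holds for every $T$. The claims on $\cO$ and $\Sigma$ follow from Lemma \ref{lem:obs} and \eqref{eq:Sigma}. \qed

\section{Estimate on the $H^1$-perturbation}\label{sec:5}
We now prove Proposition \ref{prop:H1}. From here on $\e$ and $\beta$ are fixed, and constants may depend on them, but not on time. By Proposition \ref{prop:exist} it suffices to consider large times.

\subsection{The physical energy near the shock}
In the shock case $E$ controls $h$ rather than $u$, and $\bv$ may be steep. We recover $u$ on unit time intervals, using a smooth frozen reference.

Since $j\le2(j-1-\ln j)+2$, the bound on $K$ gives $\int g(\bv)\,dx\le C$. As $\bv$ is monotone and $g$ has simple zeros,
\begin{equation}\label{eq:width}
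\int_{0\le z\le\Sigma}(\bv-v_2)\,dx+\int_{z\ge\Sigma}(v_+-\bv)\,dx\le C .
\end{equation}
Fix a large $t_0$. For $t\in[t_0,t_0+3]$, let $\widetilde U=(\tilde v,\tilde u)$ equal $\bU$ on $z\le0$. On $z\ge0$ let it be a fixed smooth monotone step in the variable $z-\Sigma(t_0)$, which goes from $U_2$ to $U_+$ on $|z-\Sigma(t_0)|\le1$. Quantities relative to $\widetilde U$ carry a tilde. By \eqref{eq:sup}, $|\dot\Sigma|\le C(1+\cD_h)$. Hence \eqref{eq:width} gives
\begin{equation}\label{eq:tilde}
\|\widetilde U-\bU\|_{L^1}+\|\widetilde U-\bU\|_{L^\infty}\le C,\qquad \int Q(v|\tilde v)\,dx\le C .
\end{equation}

\begin{lemma}\label{lem:frozen}
$\displaystyle\sup_{[t_0+1,t_0+3]}\int\tilde\eta^u\,dx+\int_{t_0+1}^{t_0+3}\!\!\int\frac{\tilde\psi_x^2}v\,dx\,dt\le C$, uniformly in $t_0$.
\end{lemma}
\begin{proof}
On $z>0$ we have $\D\widetilde U=0$. With $\tilde\chi=h-\tilde u$, the computation in Lemma \ref{lem:key} gives
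\[
\D\tilde\eta^h+\big(\tilde\varpi(\tilde\chi+s)\big)_x=-\gamma ps^2-\tilde p_x(s+\tilde\chi)-\tilde u_x\tilde\varpi .
\]
Multiply by a smooth $\omega(z)$ that rises from $0$ to $1$ on $[z_0,z_0+1]$, where $z_0=\frac23\e(t_0+\beta)$. On the support of $\omega$ we have $\alpha=1$. So $\int\omega\tilde\eta^h\le C$, and $p\le C(1+\cD_h)$ there. The terms linear in $s$ are integrated by parts:
\[
-\int\tilde p_xs=\int\tilde p_{xx}\ln v,\qquad \int\omega_x\tilde\varpi s=\int\omega_{xx}\Big(\frac p\gamma+p_2\ln v\Big).
\]
Every term other than $-\gamma\omega ps^2$ is then an integral over a bounded interval, of size at most $C(1+\cD_h)$. Hence
\[
\int_{t_0}^{t_0+1}\!\!\int\omega ps^2\,dx\,dt\le C .
\]
Since $\cD_h\in L^1(0,\infty)$ and $t_0$ is large, there is $t_1\in[t_0,t_0+1]$ at which $\int\omega ps^2\le C$ and $\cD_h$ is as small as we wish. At that time \eqref{eq:sup} gives $r\ge1/4$ on $\{\alpha\ge1/2\}$. Also $s=-r_x/(\gamma r)$ on $0\le z\le\e\tau$. So $s(t_1)$ is bounded in $L^2(\{\alpha\ge1/2\})$. Since $\psi=\chi+s$, the bounds on $E$ and \eqref{eq:tilde} give $\int\tilde\eta^u(t_1)\le C$.

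Now integrate \eqref{eq:idu} with the reference $\widetilde U$. On $z\le0$ we apply Lemma \ref{lem:exp}. On $z\ge0$ we use \eqref{eq:young}. There $\tilde u_x$ and the residuals are bounded and supported in the step, where $\int p(v|\tilde v)\le C(1+\cD_h)$. We obtain
\[
\frac d{dt}\int\tilde\eta^u\,dx+\frac14\int\frac{\tilde\psi_x^2}v\,dx\le C\int\tilde\eta^u\,dx+C(1+\cD_h+\cO)+e(t).
\]
Gronwall's inequality on $[t_1,t_0+3]$ completes the proof.
\end{proof}

In the rarefaction case the same conclusion holds with $\widetilde U=\bU$, by Proposition \ref{prop:L2}.

\subsection{Proof of Proposition \ref{prop:H1}}
Lemma \ref{lem:frozen} and \eqref{eq:tilde} bound $\|U-\bU\|_{L^2}$ once $v$ is bounded. They also bound $\int_x^{x+1}(u^2+v+v^{1-\gamma})$ uniformly in $t$ and $x$. So Lemma \ref{lem:point} gives $C^{-1}\le v\le C$.

Since $\|\widetilde U_x\|_{L^2}\le C$, it follows that $\int_t^{t+1}\|u_x\|_{L^2}^2\le C$ for all $t$. In each unit interval choose a time $t'$ with $\|u_x(t')\|_{L^2}\le C$. Apply Lemma \ref{lem:H1} on $[t',t'+2]$ with $\tilde p=p(\tilde v(t'))$. This gives
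\[
\|u_x(t)\|_{L^2}^2+\int_t^{t+1}\big(\|\D u\|_{L^2}^2+|u_x(\cdot,0)|^2\big)\,dt'\le C\qquad\text{for all }t .
\]
Then \eqref{eq:s} gives $\|v_x(t)\|_{L^2}\le C$. The bound on $U_t$ follows from $v_t=u_x-mv_x$ and $u_t=\D u-mu_x$. \qed

\appendix

\section{Global existence}\label{app:A}

\begin{lemma}\label{lem:point}
Suppose that $\int_x^{x+1}(u^2+v+v^{1-\gamma})\le M$ for all $x\ge0$ and $t\le T$, where $M\ge1$. Then $v+1/v\le CM^C$ for $t\le T$, with $C$ depending only on $\gamma$, $U_-$ and $U_0$.
\end{lemma}
\begin{proof}
Follow the particle at $(t,x)$ over $[t_e,t]$, and call its path $x(\cdot)$. Among the particles at distance at most $1/M$ ahead of it, there is one, $x'(\cdot)$, for which $v+v^{1-\gamma}\le2M^2$ at both times $t_e$ and $t$. By \eqref{eq:particle},
\[
\Delta=\ln v(x)-\ln v(x')+\int_x^{x'}(u-u_-)\qquad\text{satisfies}\qquad\dot\Delta=p(v(x))-p(v(x')).
\]
The integral is at most $A=1+u_-$ in modulus. So $\Delta\dot\Delta<0$ whenever $|\Delta|>A$, and therefore $|\Delta(t)|\le\max\{A,|\Delta(t_e)|\}$. At time $t_e$, $v(x)$ is $v_-$ or a value of $v_0$. Hence $|\ln v(t,x)|\le C+C\ln M$.
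\end{proof}

\begin{lemma}\label{lem:H1}
Let $t_0<t_1\le t_0+2$, and suppose that $M^{-1}\le v\le M$ on $[t_0,t_1]$. Suppose that some $\tilde p(x)$ with $\tilde p(0)=p(v_-)$ satisfies
\[
\|\tilde p'\|_{L^2}+\|p(v(t_0))-\tilde p\|_{L^2}+\|u_x(t_0)\|_{L^2}+\int_{t_0}^{t_1}\|u_x\|_{L^2}^2\,dt\le M .
\]
Then
\[
\sup_{[t_0,t_1]}\|u_x\|_{L^2}^2+\int_{t_0}^{t_1}\big(\|\D u\|_{L^2}^2+|u_x(t,0)|^2\big)\,dt\le C(M).
\]
Moreover, with constants depending on $M$,
\begin{equation}\label{eq:s}
\frac d{dt}\|s\|_{L^2}^2+c\|s\|_{L^2}^2\le C\big(\|\D u\|_{L^2}^2+|u_x(t,0)|^2\big).
\end{equation}
\end{lemma}
\begin{proof}
All unmarked norms are in $L^2$. Extend $\tilde p$ in time by $\D\tilde p=0$, $\tilde p(t,0)=p(v_-)$. Since $\D(p-\tilde p)=p'(v)u_x$, we have $\|p-\tilde p\|\le C$ on $[t_0,t_1]$. Put $a=u_x/v$ and $f=a-(p-\tilde p)$. Then
\[
\D u=f_x-\tilde p_x,\qquad v\,\D f=(\D u)_x+va(\gamma p-a),
\]
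and at $x=0$ we have $\D u=mu_x=mv_-f$. Multiplying by $f$, after the usual regularization in time, gives
\[
\frac d{dt}\int\frac{vf^2}2+\frac{mv_-}2f(t,0)^2+\|f_x\|^2=\int f_x\tilde p_x+\int va\Big(\frac{f^2}2+\gamma pf-af\Big).
\]
We have $\|a\|\le\|f\|+C$ and $\|f\|_{L^\infty}^2\le2\|f\|\|f_x\|$. So the right side is at most
\[
\tfrac12\|f_x\|^2+C(1+\|u_x\|^2)(1+\|f\|^2),
\]
and Gronwall's inequality gives the first claim. For \eqref{eq:s}, multiply the second equation of \eqref{eq:h} by $s$. The boundary value is $s(t,0)=u_x(t,0)/u_-$, because $v_t(t,0)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
In Eulerian coordinates let
\[
\hat u=u_++(u_--u_+)\,\zeta\Big(\frac y{1+t}\Big),\qquad \cH=\rho\Big(\frac{(u-\hat u)^2}2+Q(v|v_+)\Big).
\]
As long as the solution exists,
\[
\frac d{dt}\int\cH\,dy+\int u_y^2\,dy=mQ(v_-|v_+)+\int\Big[\hat u_y\big(u_y-p+p(v_+)\big)-\rho(u-\hat u)(\hat u_t+u\hat u_y)\Big]dy .
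\]
The derivatives of $\hat u$ are $O((1+t)^{-1})$ and are supported in $y\le2(1+t)$. Also $p+\rho(1+|u-\hat u|^2)\le C(1+\cH)$. So the right side is at most
\[
\frac12\int u_y^2\,dy+C+\frac C{1+t}\int\cH\,dy .
\]
By Gronwall's inequality, $\int\cH\,dy$ and $\int_0^t\int u_y^2\,dy\,dt'$ grow at most polynomially. The same is then true of $\int\big((u-u_+)^2+Q(v|v_+)\big)dx$. Lemma \ref{lem:point} gives polynomial bounds on $v$ and $1/v$. Finally, Lemma \ref{lem:H1}, with a fixed smooth $\tilde p$ equal to $p(v_+)$ for $x\ge1$, bounds $\|U-U_+\|_{H^1}$ on bounded time intervals. So the local solution extends to all times.
\end{proof}

\section{Time-asymptotic behavior}\label{app:B}
By Proposition \ref{prop:H1}, $U$ is bounded and uniformly H\"older continuous in $(t,x)$. Let $t_n\to\infty$ and $x_n\ge0$ be arbitrary. It suffices to show that the difference in \eqref{eq:conv} tends to zero at $(t_n,x_n)$ along a subsequence. Along a subsequence, translates of $U$ converge locally uniformly to a limit $U^\infty$ defined for all $t\in\R$, and their $x$-derivatives converge weakly in $L^2_{loc}$. Thus $U^\infty$ is a weak solution of the equations in \eqref{eq:NS}.

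In the shock case, $\dot\Sigma=\sigma p(v(t,\Sigma))/p(v_\sharp)$ is continuous and bounded. By \eqref{eq:sup} and Proposition \ref{prop:L2},
\begin{equation}\label{eq:r1}
\int_{t_n-L}^{t_n+L}\|r-1\|_{L^\infty(\{\alpha\ge1/2\})}\,dt\to0\qquad\text{for every }L .
\end{equation}
Put $z_n=x_n-m(t_n+\beta)$. After passing to a further subsequence, one of three cases occurs.

\medskip\noindent$\bullet$ ($x_n$ is bounded.) We translate in time only. Locally $\bU\to U^{BL}$ in $C^1$. Since $\cD_u\in L^1(0,\infty)$ and $\psi(t,0)=0$, we get $u^\infty=u^{BL}$. Then $\D(v^\infty-v^{BL})=0$, with zero boundary value. Every particle path meets the boundary, so $v^\infty=v^{BL}$. The pattern in \eqref{eq:conv} also converges to $U^{BL}$ on bounded sets.

\medskip\noindent$\bullet$ ($x_n\to\infty$ and, in the shock case, $|z_n-\Sigma(t_n)|\to\infty$.) We translate by $(t_n,x_n)$. By Lemma \ref{lem:ref} and \eqref{eq:width}, the translates of $\bU$ converge locally uniformly to a constant state $U_\infty$. By Lemmas \ref{lem:BL} and \ref{lem:R}, the pattern at $(t_n,x_n)$ converges to the same state. Proposition \ref{prop:H1} gives $U^\infty-U_\infty\in L^\infty_tL^2_x$. The translates of $\alpha$ converge to a constant $\alpha_\infty$.

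If $\alpha_\infty<1$, then $\cD_u\in L^1$ gives $u^\infty_x=0$. So $u^\infty=u_\infty$, the momentum equation gives $p(v^\infty)_x=0$, and hence $v^\infty=v_\infty$. If $\alpha_\infty=1$, then \eqref{eq:r1} gives $v^\infty=v_\infty$. So $u^\infty_x=\D v^\infty=0$, and hence $u^\infty=u_\infty$.

\medskip\noindent$\bullet$ (The 2-wave is a shock and $z_n-\Sigma(t_n)$ is bounded.) We use the variables $(t,z)$ and translate by $(t_n,\Sigma(t_n))$. On compact sets we eventually have $\alpha=1$ and $b=0$, since $\Sigma-2\e\tau\to\infty$. By \eqref{eq:r1}, the translates of $\bv$ converge to $v^\infty$ in $L^1_{loc}$. Since $\|\bv_z\|_{L^1(z>0)}=v_+-v_2$, we also have
\[
\bv_t+\sigma\bv_z=\sigma(1-r)\bv_z\to0\qquad\text{in }L^1_{loc}.
\]
Therefore $v^\infty=V(z-\sigma t)$ with $V$ nondecreasing. By \eqref{eq:width}, $V(-\infty)=v_2$ and $V(\infty)=v_+$. By \eqref{eq:r1}, $\Sigma(t_n+t)-\Sigma(t_n)\to\sigma t$, and $v-v_\sharp\to0$ in $L^1_{loc}$ along the curve $z=\Sigma(t_n+t)$. Hence $V(0)=v_\sharp$.

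Next, $u^\infty_z=v^\infty_t=-\sigma V'$. The $L^2$ bound on $u-\bu$, together with \eqref{eq:width}, fixes the constant of integration, so $u^\infty=u_2-\sigma(V-v_2)$. The momentum equation now says that $\sigma(\ln V)'-g(V)$ is constant. This constant is zero, because $V$ has the limit $v_2$ at $-\infty$. By \eqref{eq:shock}, $U^\infty=U^S(z-\sigma t)$. On the other hand $U^{BL}(x_n)\to U_1$ and $U^{r_1}(x_n/t_n)=U_2$ for large $n$, and
\[
z-\Sigma(t)=x-(m+\sigma)t-X(t).
\]
So the difference in \eqref{eq:conv} tends to zero in this case too.

\medskip
This proves \eqref{eq:conv}. In particular $v\to v_\sharp$ along the curve $z=\Sigma(t)$, and so
\[
\dot X(t)=\sigma\Big(\frac{p(v(t,\Sigma(t)))}{p(v_\sharp)}-1\Big)\to0 .
\]
The proof of Theorem \ref{thm:main} is complete. \qed

\end{document}
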